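\documentclass{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\bG}{\overline{G}}
\newcommand{\tp}{{}^t\!}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sJ}{\mathcal{J}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sX}{\mathcal{X}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theorema}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

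\begin{document}

\title{Gelfand-Zeitlin operators and the Jacquet-Mao transfer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We show that a Gelfand-Zeitlin transformation has a counterpart acting on Whittaker functions on the metaplectic double cover of $GL(n,F)$, and that its effect on Kloosterman integrals is that of the Fourier transform on symmetric matrices. We deduce, for all $n$, the two non-archimedean local conjectures of Jacquet and Mao: smooth transfer over every local field of characteristic different from $2$, and the fundamental lemma for the whole spherical Hecke algebra in every odd residue characteristic.
\end{abstract}

\maketitle

\section{Introduction}
Symmetric matrices and the metaplectic cover of $GL(n)$ each carry a family of Kloosterman integrals, and Jacquet \cite{J1} conjectured that the two families are the same. This is the local part of a comparison of trace formulae, designed to show that orthogonal periods detect the image of the metaplectic correspondence. We begin with the definitions.

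Let $F$ be a non-archimedean local field of characteristic $\neq 2$, with ring of integers $\sO$, uniformiser $\varpi$ and $q$ residue classes. Fix a nontrivial additive character $\psi$ and the self-dual measure on $F$. Let $T,N,N^-$ be the diagonal, upper unipotent and lower unipotent subgroups of $G=GL(n,F)$, and put $\theta(u)=\psi(\sum u_{i,i+1})$ on $N$ and $\theta(l)=\psi(\sum l_{i+1,i})$ on $N^-$. Let $\Sym_n$ be the space of symmetric matrices and $S_n=\Sym_n\cap\, G$. The double cover $\tG$ of $G$ splits over $N$ and $N^-$, and it has a section $\bs$ over $T$, normalised in the Appendix. For $a\in T$, $\Phi\in C_c^\infty(S_n)$ and a genuine $f\in C_c^\infty(\tG)$, set
\begin{equation} I(a,\Phi)=\int_N\Phi(\tp uau)\theta(u)^2du,\quad J(a,f)=\int_{N^-\times N}f\bigl(l\,\bs(a)u\bigr)\theta(l)\theta(u)\,dl\,du.\end{equation}
We say that $f$ and $\Phi$ {\em match} if
\begin{equation} I(a,\Phi)=\tau(a)J(a,f)\enskip\text{for all $a\in T$, where}\enskip \tau(a)=\prod_{i=1}^n\bigl(|a_i|^{1/2}\mu(a_i)\bigr)^{n-i}\label{match}\end{equation}
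and $\mu$ is the normalised Weil index. Our first result is the smooth transfer conjecture.
\begin{theorema} Every $\Phi\in C_c^\infty(S_n)$ matches a genuine $f\in C_c^\infty(\tG)$, and every genuine $f\in C_c^\infty(\tG)$ matches a $\Phi\in C_c^\infty(S_n)$.\label{A}\end{theorema}

Suppose now that $q$ is odd and that $\psi$ has conductor $\sO$; we call this the {\em unramified case}. The Satake isomorphisms assign to every $h$ in the spherical Hecke algebra $\sH$ of $G$ a genuine spherical function $\tilde h$ on $\tG$ (see the Appendix). Let $\Phi_0$ be the characteristic function of $S_n\cap GL(n,\sO)$, and let $\sH$ act on functions on $S_n$ by
\begin{equation}(\Phi\ast h)(s)=\int_G\Phi(\tp ysy)\,h(y^{-1})\,|\det y|^{-(n-1)/2}dy.\label{act}\end{equation}
Our second result is the fundamental lemma.
\begin{theorema} In the unramified case, $\tilde h$ matches $\Phi_0\ast h$ for every $h\in\sH$.\label{B}\end{theorema}

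The case $n=2$ goes back to Jacquet \cite{J0} and rests on the evaluation of Sali\'e sums. For the unit element of $\sH$, the fundamental lemma was proved by Mao \cite{Mao} for $n=3$, and by Do \cite{Do} for all $n$ in positive characteristic, using the geometric method of Ng\^o \cite{Ngo}. Do later carried this over to characteristic zero for sufficiently large residue characteristic. To our knowledge both theorems are new for general $n$, and so is the case of the unit element over $p$-adic fields with $p$ small. We do not treat archimedean fields or global applications.

For Hermitian matrices, Jacquet proved the analogous statements \cite{J2,J3} by showing that the Fourier transforms on the two sides preserve matching. Offen \cite{Of} established the half of this argument which concerns symmetric matrices. The obstacle to the other half is that $\tG$ does not lie in a vector space, so it has no evident Fourier transform.

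Our substitute has an analogue in the work of Bielawski and Pidstrygach \cite{BP}. They explain that Gelfand-Zeitlin flows require no linear structure: they are residual actions, coming from auxiliary copies of $T^\ast GL(i)$, one for each corner of a matrix. On the reduction of $T^\ast GL(n)$ by a unipotent group, which consists of pairs $(g,C)$ with $C$ a companion matrix, the flows of the largest corner take the form $(g,C)\mapsto(p(C)g,C)$. Whittaker functions are the quantum version of this manifold, and the transformation with $p(C)=C$ corresponds to our operator
\begin{equation}\sV W(g)=\int W(Cg)\,\psi(\tr C)\,dC.\label{V}\end{equation}
On the linear group such integrals are familiar from the functional equation in \cite{JPS}. What matters here is that companion matrices lift to $\tG$, so that \eqref{V} makes sense on the cover. In the first part of the paper we compute the effect of $\sV$ on $J$, one corner at a time, and find that it agrees with the effect of the Fourier transform on $I$. In the second part we deduce Theorem \ref{A} and the case $h=1$ of Theorem \ref{B}, following Jacquet's strategy. We then show that the composite of $\sV$ with a twist of itself is a generating series for the Hecke algebra, on both sides, which gives Theorem \ref{B}.

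\tableofcontents

\part{Two transforms}

\section{Hessenberg matrices and the operator $\sV$}

{\sl Notation.} The elements $u_i(c),l_i(c),w_i,h_i(c),d_i(c)$ of $\tG$ are defined in the Appendix. A prime indicates the lower-right corner of size $n-1$; thus $a=(a_1,a')$ and $\tG'\subset\tG$. For $v,z\in F^{n-1}$, we write $l[v]$ for the unipotent matrix with $v$ in the first column and $u[z]$ for the one with $z$ in the first row. The upper-left $i\times i$ minor is $\Delta_i$.

\subsection{The lift}
Let $\sX$ be the affine space of matrices $x$ with $x_{i,i+1}=1$ and $x_{ij}=0$ for $j>i+1$. It is stable under multiplication by $N^-$ on either side, and
$$\psi\bigl(\tr(l_1xl_2)\bigr)=\theta(l_1)\psi(\tr x)\theta(l_2),\qquad l_1,l_2\in N^-.$$
The companion matrices $\sC\subset\sX$ are those whose entries on and below the diagonal vanish outside the first column. Multiplication $N^-\times\sC\rightarrow\sX$ is a measure-preserving bijection. Put
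$$\widetilde{\sX}=N^-d_n(F^\times)\,w_{n-1}\cdots w_1\,N^-\subset\tG.$$
This set projects onto $\sX\cap G$. The projection is injective, because conjugation respects the lifts of unipotent elements. We write $\tilde x$ for the point over $x$.

\begin{lemma} Let $n\geq2$ and $x\in\sX\cap G$, with $x_{11}=c\neq0$. Then $x=l[v]\diag(c,x')u_1(1/c)$ for unique $v$ and $x'\in\sX'$. We have $dx=|c|^{n-1}dc\,dv\,dx'$, $\tr x=c+v_1+\tr x'$, and
\begin{equation}\tilde x=(-1,c)^{n-1}\,l[v]\,\tilde x'\,d_1(c)\,u_1(1/c).\label{lift}\end{equation}\label{corner}\end{lemma}
\begin{proof} Only \eqref{lift} needs an argument, and it is enough to show that its right-hand side lies in $\widetilde\sX$. By \eqref{hd} and \eqref{rank1},
$$d_1(c)u_1(1/c)=(-1,c)\,d_2(c)\,l_1(1/c)\,w_1\,l_1(c).$$
By \eqref{wd}, $\tilde x'd_2(c)\in(-1,c)^{n-2}\widetilde\sX'$. Finally $\widetilde\sX'\,l_1(1/c)w_1\subset\widetilde\sX$, since $\tG'$ normalises the group of all $l[v]$ and $w_1^{-1}(N^-)'w_1\subset N^-$.\end{proof}

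\subsection{Singular matrices}
We shall need test functions whose support reaches $\det=0$. The matrices in $G$ which differ from the identity only in the last row form a group. It lifts to the subgroup $P\subset\tG$ generated by its unipotent radical and $d_n(F^\times)$. The map $g\mapsto(Pg,\text{last row of $g$})$ identifies $\tG$ with a dense open subset of
$$\bG=(P\backslash\tG)\times F^n,$$
which is a double cover of the set of matrices whose first $n-1$ rows are independent. The right action of $\tG$ extends to $\bG$. So does the left action of $N^-$, since $N^-$ normalises $P$. As $\widetilde\sX$ is $P$-stable, $x\mapsto\tilde x$ extends to a continuous map $\sX\rightarrow\bG$.

The integrals $J(a,f)$ converge for genuine $f\in C_c^\infty(\bG)$, the integrals $I(a,\Phi)$ converge for $\Phi\in C_c^\infty(\Sym_n)$, and we use \eqref{match} for these functions too.

\subsection{The operator}
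By a {\em Whittaker function} we mean a smooth genuine $W$ on $\tG$ with $W(lg)=\theta(l)^{-1}W(g)$ for $l\in N^-$, whose support is compact modulo $N^-$ on each set $|\det|=\text{const}$. Put
$$J(a,W)=\int_NW\bigl(\bs(a)u\bigr)\theta(u)\,du,\qquad W_f(g)=\int_{N^-}f(lg)\theta(l)\,dl,$$
so that $J(a,W_f)=J(a,f)$. Every Whittaker function of compact support modulo $N^-$ is $W_f$ for some $f\in C_c^\infty(\tG)$.

For a genuine $f\in C_c^\infty(\bG)$ and $g\in\tG$, define
\begin{equation}\sV f(g)=\int_{\sX}f(\tilde xg)\psi(\tr x)\,dx=\int_\sC W_f(\tilde Cg)\psi(\tr C)\,dC.\end{equation}
This depends only on $W_f$, and we also denote it by $\sV W_f$. The operator $\sV$ commutes with right translations. For $n\geq2$, let $V_f(c,g)$ be the integral of $f(\tilde xg)\psi(\tr x)$ over the slice $x_{11}=c$ of $\sX$. Thus $\sV f(g)=\int V_f(c,g)\,dc$, and replacing $x$ by $xl$ gives
\begin{equation}V_f(c,lg)=\theta(l)^{-1}V_f(c+l_{21},g),\qquad l\in N^-.\label{shift}\end{equation}

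\begin{lemma} There is a constant $A>0$, depending on $f$, with the following properties. Let $g=ltk$, where $l\in N^-$, $t$ lies over $T$ and $k$ lies over $GL(n,\sO)$.
\begin{itemize}
\item[(i)] If $V_f(c,g)\neq0$ for some $c$, then $|t_i|\geq A$ for all $i\geq2$.
\item[(ii)] If $\sV f(g)\neq0$, then $|t_i|\geq A$ for all $i$. Hence $\sV f$ is a Whittaker function.
\end{itemize}
In the unramified case we can take $A=1$, if $f$ is invariant under $K$ on the right and under translation of the last row by $\sO^n$.\label{support}\end{lemma}
\begin{proof} By \eqref{shift} we may assume that $l=1$. The function $f$ is invariant under translation of the last row by some lattice $L$. Adding $\xi g^{-1}$, $\xi\in L$, to the last row of $x$ multiplies our integral by $\psi(\xi g^{-1}e_n)$, which must therefore be $1$. Since $g^{-1}e_n=t_n^{-1}k^{-1}e_n$, this bounds $|t_n|$ from below.

Next, there is $\epsilon>0$, independent of $k$, such that $f$ is right-invariant under $k^{-1}l_i(y)k$ for $|y|\leq\epsilon$. We have $gk^{-1}l_i(y)k=l_i(yt_{i+1}/t_i)g$. So, for $i\geq2$, \eqref{shift} gives $\psi(yt_{i+1}/t_i)=1$ for all such $y$, which bounds $|t_{i+1}/t_i|$ from above. After integration over $c$ the same applies to $i=1$. For the last assertion take $L=\sO^n$ and $\epsilon=1$.\end{proof}

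\section{The effect on Kloosterman integrals}

Let $\Omega(b_1,\dots,b_n)$ be a function on $T$. We define functions $\Omega_i$ and $\Omega_i^\ast$ of $(b_1,\dots,b_i,a_{i+1},\dots,a_n)\in(F^\times)^n$ by descending induction. Put $\Omega_n=\Omega_n^\ast=\Omega$ and
\begin{equation}\Omega_{i-1}=\int_F\Omega_i^\ast\,\psi(b_i/a_i)\,db_i,\qquad \Omega_i^\ast=(b_i,a_{i+1}\cdots a_n)\,\psi(-a_{i+1}/b_i)\,\Omega_i\quad(0<i<n).\label{steps}\end{equation}
\begin{definition} The function $\Omega$ is {\em admissible} if, at every stage and for all values of the other variables, $b_i\mapsto\Omega_i^\ast$ extends to an element of $C_c^\infty(F)$. In this case we put
$$Z\Omega(a)=|\det a|^{-1}\varepsilon(a)\,\Omega_0(a),\qquad\varepsilon(a)=\prod_{i<j}(a_i,a_j).$$\end{definition}
Admissible functions form a vector space, on which $Z$ is linear.

\subsection{The metaplectic group}
\begin{proposition} Let $f\in C_c^\infty(\bG)$ be genuine. Then $\Omega=\tau^2J(\cdot,f)$ is admissible and $Z\Omega=\tau^2J(\cdot,\sV f)$.\label{met}\end{proposition}
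\begin{proof} For $n=1$ this is the definition of $\sV$. Let $n\geq2$. For $b\in F^\times$ and $k\in\tG'$ put
\begin{equation}f_b(k)=\iint f\bigl(l[v]\,k\,d_1(b)\,u[z]\bigr)\psi(v_1+z_1)\,dv\,dz.\label{fb}\end{equation}
The argument of $f$ extends to a homeomorphism of $F^{n-1}\times\bG'\times F^{n-1}$ onto the closed subset $g_{11}=b$ of $\bG$. Hence $f_b\in C_c^\infty(\bG')$, and $J\bigl((b,b'),f\bigr)=J(b',f_b)$.

Fix $a$, and suppose that $V_f(c,\bs(a)u)\neq0$. Write $\bs(a)u=ltk$. The largest absolute value of an $i\times i$ minor in the first $i$ rows is $|t_1\cdots t_i|$, and by Lemma \ref{support}(i) it is at most $A^{i-n}|\det a|$. Among these minors are the $a_1\cdots a_iu_{ij}$. Thus $u$ lies in a compact set independent of $c$, and then $c$ is bounded as well. Consequently
$$J(a,\sV f)=\int_FE(c)\,dc,\quad\text{where}\enskip E(c)=\int_NV_f\bigl(c,\bs(a)u\bigr)\theta(u)\,du\enskip\text{lies in $C_c^\infty(F)$.}$$

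Let $c\neq0$ and $b=ca_1$. Write $u=u'u[z]$ and $m=\bs(a')u'$, and let $m_1$ be the first row of $m\in\tG'$. Lemma \ref{corner} and \eqref{block} give
$$\tilde x\,\bs(a)u=\bigl(c,(-1)^{n-1}\det a'\bigr)\,l[v]\,\tilde x'm\,d_1(b)\,u[z+m_1/b].$$
The first entry of $m_1$ is $a_2$. Integrating over $v,z,x'$ and then over $u'$, we obtain
$$E(c)=|c|^{n-1}\bigl(c,(-1)^{n-1}\det a'\bigr)\,\psi(c-a_2/b)\,J(a',\sV f_b).$$
Now $\tau(a)^2=|a_1|^{n-1}(-1,a_1)^{n-1}\tau(a')^2$. The inductive hypothesis, applied to $f_b$, shows that the stages $i\geq2$ of \eqref{steps} are admissible, and that
$$\tau(a)^2E(b/a_1)=|\det a'|^{-1}\varepsilon(a)\,\Omega_1^\ast(b,a')\,\psi(b/a_1).$$
So the last stage is admissible too. Since $dc=|a_1|^{-1}db$, the formula follows.\end{proof}

\subsection{Symmetric matrices}
For $\Phi\in C_c^\infty(\Sym_n)$, let $\hat\Phi(y)=\int\Phi(s)\psi(\tr sy)\,ds$, where $ds=\prod_{i\leq j}ds_{ij}$. Put $\kappa=\gamma(1)|2|^{-1/2}$ and, for $s\in S_n$,
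\begin{equation}\sU\Phi(s)=\kappa^{-n(n-1)/2}\,|\det s|^{-(n+1)/2}\,\mu(\det s)\,\mu(s)^{-n}\,\hat\Phi(s^{-1}).\label{U}\end{equation}
This function has compact support on each set $|\det|=\text{const}$, and $\sU$ commutes with the action $s\mapsto\tp gsg$ of $G$. The next statement is, in substance, Offen's inversion formula \cite{Of}. We prove it in order to fix the constants.

\begin{proposition} Let $\Phi\in C_c^\infty(\Sym_n)$. Then $\Omega=\tau I(\cdot,\Phi)$ is admissible and $Z\Omega=\tau I(\cdot,\sU\Phi)$.\label{sym}\end{proposition}
\begin{proof} Put $\sF\Phi(s)=\hat\Phi(s^{-1})$. Since $\mu(a)=\varepsilon(a)\mu(\det a)$, the formula to be proved is
\begin{equation}\tau(a)I(a,\sF\Phi)=\kappa^{n(n-1)/2}|\det a|^{(n-1)/2}\mu(a)^{n-1}\Omega_0(a).\label{goal}\end{equation}
It is clear for $n=1$. Let $n\geq2$, and define $\Phi_b\in C_c^\infty(\Sym_{n-1})$ by
$$\Phi_b(k)=\int\Phi\bigl(\tp u[y]\diag(b,k)u[y]\bigr)\psi(2y_1)\,dy,$$
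so that $I\bigl((b,b'),\Phi\bigr)=I(b',\Phi_b)$.

Let $Y=(\tp uau)^{-1}$, and let $E(b,u)$ be the integral of $\Phi(s)\psi(\tr sY)$ over the slice $s_{11}=b$. Up to the factor $\psi(bY_{11})$, this is a partial Fourier transform of $\Phi$. Hence, on its support, $b$ and all entries of $Y$ other than $Y_{11}$ are bounded. Writing $u=u'u[z]$ and $m=\tp u'a'u'$, these entries are those of $m^{-1}$ and $-zm^{-1}$. So $u$ is bounded, and $E(b)=\int E(b,u)\theta(u)^2du$ is an element of $C_c^\infty(F)$ with integral $I(a,\sF\Phi)$.

For $b\neq0$ and $s=\tp u[y]\diag(b,k)u[y]$, we have $ds=|b|^{n-1}db\,dy\,dk$ and
$$\tr sY=b/a_1+b\,(z-y)m^{-1}\,\tp(z-y)+\tr km^{-1}.$$
We integrate over $z$ by means of \eqref{weil}. As $\mu(bm^{-1})=\mu(b)^{n-1}\mu(a')(b,\det a')$ and $m_{11}=a_2$, the result is
$$E(b)=\kappa^{n-1}|\det a'|^{1/2}\mu(a')\bigl(|b|^{1/2}\mu(b)\bigr)^{n-1}(b,\det a')\,\psi\Bigl(\frac b{a_1}-\frac{a_2}b\Bigr)I(a',\sF\Phi_b).$$
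Admissibility and \eqref{goal} follow by induction.\end{proof}

Since \eqref{match} says that $\tau^2J=\tau I$, we conclude:
\begin{corollary} If $f$ matches $\Phi$, then $\sV f$ matches $\sU\Phi$.\hfill$\Box$\label{commute}\end{corollary}

\part{Matching}

\section{Smooth transfer}

Let $\sJ_n$ be the space of functions $\tau^2J(\cdot,f)$ with $f\in C_c^\infty(\tG)$ genuine, and $\sI_n$ the space of functions $\tau I(\cdot,\Phi)$ with $\Phi\in C_c^\infty(S_n)$. Theorem \ref{A} asserts that $\sJ_n=\sI_n$. This is trivial for $n=1$, and we assume it for all smaller sizes. Both spaces are stable under multiplication by locally constant functions of $\det a$, and $\sI_n$ is also stable under multiplication by $\mu(a)$.

\subsection{Test functions with a nonzero minor} For $1\leq i<n$, let $\sJ^{(i)}$ and $\sI^{(i)}$ be the subspaces coming from test functions supported in $\Delta_i\neq0$.
\begin{lemma} $\sJ^{(i)}=\sI^{(i)}$.\label{levi}\end{lemma}
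\begin{proof} Write $a=(a^1,a^2)$, with blocks of sizes $i$ and $n-i$. The set $\Delta_i\neq0$ in $\tG$ is the product of two unipotent radicals and the preimage of $GL(i)\times GL(n-i)$. Integration over the radicals against $\theta$ maps test functions onto the genuine test functions on this preimage. The latter are sums of functions $g^2g^1\mapsto f^1(g^1)f^2(g^2)$. Unipotent elements of one block commute with the other block, and $\bs(a)=\bs(a^2)\bs(a^1)$. Hence the $J(a,f)$ in question are exactly the sums of products $J(a^1,f^1)J(a^2,f^2)$. The same holds for $I$. Finally,
$$\tau(a)=\tau(a^1)\tau(a^2)\bigl(|\det a^1|^{1/2}\mu(a^1)\bigr)^{n-i},$$
and the square of the last factor is a function of $\det a^1$. Thus $\sJ^{(i)}=\sJ_i\otimes\sJ_{n-i}$ and $\sI^{(i)}=\sI_i\otimes\sI_{n-i}$.\end{proof}

\subsection{Central integrals}
Let $D$ be the closed set $\Delta_1=\dots=\Delta_{n-1}=0$, and $w_0$ the antidiagonal permutation matrix. An orbit of $N^-\times N$ is {\em relevant} if the character is trivial on its stabilisers. The relevant orbits in $G$ are those of the block diagonal matrices whose blocks are scalar multiples of antidiagonal permutation matrices \cite{J2}. The cover does not affect this, since stabilisers are unipotent.

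The relevant $N$-orbits in $S_n$ have the same representatives (cf. \cite{Of}). Indeed, each orbit contains a symmetric monomial matrix $s$. Its stabiliser is the fixed group of the involution $\iota$ induced by transposition on its stabiliser in $N^-\times N$. The linear form defining the character is $\iota$-invariant, so it vanishes on all elements $Y$ of the larger Lie algebra as soon as it vanishes on the $Y+\iota Y$.

Thus, on both sides, the relevant orbits in $D$ are those of $zw_0$, $z\in F^\times$, and their union is closed. Fix a lift of $w_0$ and define the {\em central integrals}
$$f^c(z)=W_f\bigl(\bs(z\cdot1)w_0\bigr),\qquad\Phi^c(z)=\int_{N/N_{w_0}}\Phi(z\,\tp uw_0u)\theta(u)^2du,$$
where $N_{w_0}$ is the stabiliser. They belong to $C_c^\infty(F^\times)$. By the localisation principle \cite[\S6]{BZ}, a set containing no relevant orbit carries no nonzero equivariant distribution. So, if $f^c=0$, the restriction of $f$ to $D$ vanishes in the twisted coinvariants, and $f$ has the same integrals as a function supported off $D$. The same holds for $\Phi$. Therefore
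\begin{equation}f^c=0\Rightarrow\tau^2J(\cdot,f)\in\sum_i\sJ^{(i)},\qquad\Phi^c=0\Rightarrow\tau I(\cdot,\Phi)\in\sum_i\sI^{(i)}.\label{null}\end{equation}

\begin{lemma} Every element of $C_c^\infty(F^\times)$ is the central integral of $\sV f$ for some $f\in C_c^\infty(\tG)$ supported in $\Delta_{n-1}\neq0$. It is also the central integral of $\sU\Phi$ for some $\Phi\in C_c^\infty(S_n)$ supported in $\Delta_{n-1}\neq0$.\label{onto}\end{lemma}
\begin{proof} Let $A_z$ be the affine space of matrices with $g_{ij}=0$ for $i+j<n$ and $g_{ij}=z$ for $i+j=n$. Then $A_z=\sX zw_0$. So the central integral of $\sV f$ at $z$ is the integral of $f$ over $A_z$ against a nowhere vanishing locally constant function.

The inverses $y$ of the matrices $z\,\tp uw_0u$ fill the affine space of symmetric matrices with $y_{ij}=0$ for $i+j>n+1$ and $y_{ij}=1/z$ for $i+j=n+1$. On this space $\theta(u)^2=\psi(-z\sum_{i+j=n}y_{ij})$. By Fourier inversion, the central integral of $\sU\Phi$ is a nowhere vanishing locally constant function of $z$ times
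$$\int_{A_z\cap\Sym_n}\Phi(s)\,\psi\bigl(z^{-1}\tr sw_0\bigr)\,ds.$$

On $A_z$ we have $\Delta_{n-1}=\pm z^{n-1}$. The union of the $A_z$ is closed in $\Delta_{n-1}\neq0$, it is isomorphic to $F^\times\times A_1$, and each $A_z$ contains invertible symmetric matrices. Test functions concentrated near such a matrix produce all functions supported near $z$, and we add these up.\end{proof}

\subsection{Proof of Theorem \ref{A}}
Let $f_1\in C_c^\infty(\tG)$ be genuine. By Lemma \ref{onto}, there are $f$, supported in $\Delta_{n-1}\neq0$, and $\rho\in C_c^\infty(F^\times)$ such that $W=\rho(\det)\sV f$ has the same central integral as $f_1$. By Lemma \ref{levi}, $f$ matches some $\Phi$. By Corollary \ref{commute}, $W$ matches $\rho(\det)\sU\Phi\in C_c^\infty(S_n)$. By \eqref{null} and Lemma \ref{levi}, $W_{f_1}-W$ also matches an element of $C_c^\infty(S_n)$. Hence $\sJ_n\subset\sI_n$. Exchanging the two sides gives the opposite inclusion.\hfill$\Box$

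\section{The unit element}

From now on we are in the unramified case. The following uncertainty principle is a variant of the one used by Jacquet in \cite{J3}.

\begin{lemma} Let $\Omega$ be admissible. Suppose that $|b_1|<1$ and $|b_1\cdots b_i|\leq1$, $i=2,\dots,n$, on the support of $\Omega$, and that $|a_1\cdots a_n|\geq1$ on the support of $Z\Omega$. Then $\Omega=0$.\label{unique}\end{lemma}
\begin{proof} Suppose not, and let $(r_1,\dots,r_n)$ be the lexicographically largest value of $(|b_1|,\dots,|b_n|)$ on the support of $\Omega$. If $|b_j|=r_j$ for $j<i$, then $\Omega_i^\ast$ vanishes for $|b_i|>r_i$. Consequently:
\begin{itemize}\item[($\ast$)] for such $b_1,\dots,b_{i-1}$, the function $\Omega_{i-1}$ of $1/a_i$ is invariant under translation by the ball of radius $1/r_i$.\end{itemize}
In particular, if this function is not zero, it is nonzero at a point with $|a_i|\leq r_i$.

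Call a point {\em extremal for $\Omega_i$} if $\Omega_i\neq0$ there, $|b_j|=r_j$ for $j\leq i$, and $|a_j|\leq r_j$ for $j>i$. Extremal points exist for $\Omega_n$. We have just seen that an extremal point for $\Omega_i$ yields one for $\Omega_{i-1}$, with the same $a_{i+1},\dots,a_n$. At an extremal point for $\Omega_0$,
$$1\leq|a_1\cdots a_n|\leq r_1\cdots r_n\leq1.$$
Hence $r_1\cdots r_n=1$, and $|a_j|=r_j$ for $j>i$ at every extremal point of every $\Omega_i$.

Let $0<i<n$, and take an extremal point for $\Omega_i$. We let $b=b_i$ and $a=a_{i+1}$ vary on the spheres $|b|=r_i$ and $|a|=r_{i+1}$, keeping the other variables fixed. By ($\ast$), $\Omega_i$ is independent of $a$. The Fourier transform $\Omega_{i-1}$ of $\Omega_i^\ast$ vanishes for $|1/a_i|>1/r_i$, so $\Omega_i^\ast$ is independent of $b$. It follows that neither vanishes on these spheres, and that
$$(b,a)\,\psi(-a/b)=\alpha(b)\beta(a)$$
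for some functions $\alpha,\beta$. Compare the four points $(\pm b,\pm a)$. Since $(-1,-1)=1$, we get $\psi(4a/b)=1$ on the spheres, so that $r_{i+1}\leq r_i$. Thus $1>r_1\geq\dots\geq r_n$, which contradicts $r_1\cdots r_n=1$.\end{proof}

Let $\overline K=(P\backslash PK)\times\sO^n\subset\bG$. Since $P\cap(\pm K)\subset K$, the sets $\overline K$ and $-\overline K$ are disjoint. Let $f^\flat$ be the genuine function equal to $1$ on $\overline K$ and supported on $\pm\overline K$. Let $\Phi^\flat$ be the characteristic function of $\Sym_n(\sO)$.

\begin{proposition} $f^\flat$ matches $\Phi^\flat$. In particular, Theorem \ref{B} holds for $h=1$.\label{unit}\end{proposition}
\begin{proof} This is clear for $n=1$. For $n\geq2$, put $\Omega=\tau^2J(\cdot,f^\flat)-\tau I(\cdot,\Phi^\flat)$. It is admissible, and $|b_1\cdots b_i|\leq1$ on its support for all $i$, because these products are minors.

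If $|b|=1$, then $v$ and $z$ in \eqref{fb} must be integral, so $f^\flat_b$ is the function $f^\flat$ of size $n-1$. Likewise $\Phi^\flat_b$ is the function $\Phi^\flat$ of size $n-1$, and $\tau(b,b')=\tau(b')$. By induction, $\Omega$ vanishes where $|b_1|=1$.

Both $\sV f^\flat$ and $\sU\Phi^\flat$ vanish where $|\det|<1$: the first by Lemma \ref{support}, the second because $\hat\Phi^\flat=\Phi^\flat$. By Propositions \ref{met} and \ref{sym}, Lemma \ref{unique} applies, and $\Omega=0$. The last statement follows by restriction to $|\det|=1$.\end{proof}

\begin{remark} For $n=2$ and $a=(\varpi,\varpi^{-1})$, the proposition is Sali\'e's identity
$$\sum_{x\in(\sO/\varpi)^\times}(-x,\varpi)\,\psi\Bigl(\frac{x-x^{-1}}\varpi\Bigr)=q^{1/2}\mu(\varpi)^{-1}\sum_{y^2\equiv-1}\psi\Bigl(\frac{2y}\varpi\Bigr).$$\end{remark}

\section{The Hecke algebra}

We identify both Hecke algebras with the ring $\Lambda$ of symmetric Laurent polynomials in $Y_1,\dots,Y_n$, and write $W\ast\phi$ and $\Phi\ast\phi$ for the actions of $\phi\in\Lambda$. A function has {\em degree $d$} if it is supported where $\det$ has valuation $d$. A homogeneous $\phi$ of degree $j$ raises degrees by $2j$. Put
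$$Q^+=\prod_i(1-q^{n-1}Y_i),\qquad Q^-=\prod_i(1-q^{-n}Y_i^{-1}),\qquad R=\frac{Q^+}{Q^-}=\sum_{j\leq n}R_j,$$
where $1/Q^-$ is expanded in descending powers and $R_j$ has degree $j$.

For a locally constant function $\eta$ on $F^\times$ and inputs of compact support, define
$$\sV_\eta W(g)=\sV\bigl[\eta(\det(\cdot)/\det g)\,W\bigr](g),\qquad\sU_\eta\Phi(s)=\sU\bigl[\eta(\det(\cdot)/\det s)\,\Phi\bigr](s).$$
Thus $\sV_\eta$ is obtained by inserting $\eta(\det x)$ in the definition of $\sV$. These operators commute with $\Lambda$. By Corollary \ref{commute}, applied for each value of $\det a$, they preserve matching. We shall show that, for
\begin{equation}\eta_0(c)=\mu(c)^{-1}|c|^{-1/2},\end{equation}
both $\sV\sV_{\eta_0}$ and $\sU\sU_{\eta_0}$ act as $R$. Here a composite is formed by applying the second operator to each homogeneous component of the output of the first. We shall see that the resulting sums are finite in every degree.

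\subsection{The metaplectic group}
Let $\sM$ be the space of right $K$-invariant Whittaker functions of compact support modulo $N^-$. For $t$ over $T$, put $W^\circ(t)=\delta(t)^{1/2}W(t)$. We call $t$ {\em $r$-deep} if $|t_i/t_{i+1}|\geq q^r$ for all $i$. Conjugation by a sufficiently deep $t$ moves any given compact subset of $N^-$ into $K$. Hence, for $\phi=\sum\phi_\lambda Y^\lambda$, all $W\in\sM$ and all $t$ deep enough in terms of $\phi$,
\begin{equation}(W\ast\phi)^\circ(t)=\sum_\lambda\phi_\lambda\,W^\circ\bigl(t\,\bs(\varpi^{-2\lambda})\bigr).\label{deepH}\end{equation}

\begin{lemma} Let $E:\sM\rightarrow\sM$ be linear and commute with $\Lambda$. If, for some $r$, every $EW$ vanishes at all $r$-deep points, then $E=0$.\label{rigid}\end{lemma}
\begin{proof} Suppose that $W_1=EW\neq0$. Choose $t$ over $T$ with $W_1(t)\neq0$ and $\delta(t)$ maximal. Choose $t_0=\bs(\varpi^{2\lambda})$ such that $t_0$ and $tt_0$ are $\max(r,1)$-deep, and let $\tilde h\neq0$ be a Hecke function supported on $\pm Kt_0K$. If $y=lt_1k$ lies in $\pm Kt_0^{-1}K$, then $\delta(t_1)\geq\delta(t_0)^{-1}$, with equality only for $y\in\pm t_0^{-1}K$. Only this coset contributes to $(W_1\ast\tilde h)(tt_0)$, which is therefore nonzero. But $W_1\ast\tilde h=E(W\ast\tilde h)$ vanishes at $tt_0$.\end{proof}

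\begin{lemma} Let $r\geq0$, and let $\eta$ be invariant under $1+\varpi\sO$ and vanish for $|c|<q^{-r}$. If $W\in\sM$ and $t$ is $(r+n)$-deep, then
\begin{equation}\sV_\eta W(t)=\int_{|c_i|\leq q}\eta(c_1\cdots c_n)\,\tau(\mathbf c)^2\,\psi(c_1+\dots+c_n)\,W\bigl(\bs(\mathbf c)t\bigr)\,d\mathbf c,\label{deepV}\end{equation}
where $\mathbf c=\diag(c_1,\dots,c_n)$.\label{deep}\end{lemma}
\begin{proof} Elements of $1+\varpi\sO$ are squares, so their images under $d_1$ lie in $K$ and commute with $t$. The integral of $\psi$ over $c(1+\varpi\sO)$ vanishes for $|c|>q$. This proves the case $n=1$.

Let $n\geq2$, and let $V(c)$ be the contribution of the slice $x_{11}=c$ to $\sV_\eta W(t)$. If $|c|\geq|t_2/t_1|$, then $t^{-1}u_1(1/c)t\in K$, and Lemma \ref{corner} gives
$$V(c)=|c|^{n-1}(-1,c)^{n-1}\psi(c)\int_{\sC'}\eta(c\det x')\,\psi(\tr x')\,W\bigl(\tilde x'd_1(c)t\bigr)\,dx'.$$
As before, the range $|c|>q$ contributes nothing.

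Let $|t_2/t_1|\leq|c|\leq q$, and write $t=d_1(t_1)t'$. By \eqref{block}, the last integral is the value at $t'$ of the operator of size $n-1$, with weight $\eta(c\,\cdot)(ct_1,\cdot)$, on the function $W(d_1(ct_1)\,\cdot)$. The inductive hypothesis applies, with $r+1$ in place of $r$. Moving $d_1(ct_1)$ back, we see that $V(c)$ is the integral in \eqref{deepV} over $c_2,\dots,c_n$, with $c_1=c$. In particular it vanishes unless $|c|\geq q^{-r-n+1}$, and so it vanishes for $|c|=|t_2/t_1|$.

Finally, let $|c|<|t_2/t_1|$, and take $y$ with $|y|=|t_2/t_1|$. Then $t^{-1}l_1(y)t\in K$, and \eqref{shift} gives $V(c)=\psi(-y)V(c+y)=0$.\end{proof}

\begin{proposition} For $W\in\sM$, we have $\sV\sV_{\eta_0}W=W\ast R$.\label{Rmet}\end{proposition}
\begin{proof} The component of $\sV$ or $\sV_{\eta_0}$ which raises degrees by $k$ is obtained by restricting the weight to $|c|=q^k$. It maps $\sM$ to itself, and for $k>n$ it vanishes by Lemmas \ref{deep} and \ref{rigid}. So each component of $\sV\sV_{\eta_0}$ is a finite sum. By Lemma \ref{rigid}, it is enough to compare it with the corresponding component of $R$ at sufficiently deep points $t$.

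Apply \eqref{deepV} twice, with variables $c_i$ for $\sV$ and $c_i'$ for $\sV_{\eta_0}$. We have
$$\tau(\mathbf c)^2\delta(\mathbf c)^{-1/2}=\prod_i|c_i|^{(n-1)/2}(-1,c_i)^{n-i},$$
and, by \eqref{dd} and \eqref{mu},
$$\mu(c_1'\cdots c_n')^{-1}\,\bs(\mathbf c')=\prod_i\mu(c_i')^{-1}\cdot d_1(c_1')\cdots d_n(c_n').$$
Thus the twist reverses the order of the factors. The value of $(\sV\sV_{\eta_0}W)^\circ$ at $t$ is therefore the integral of
$$\prod_i\Bigl(|c_ic_i'|^{(n-1)/2}(-1,c_ic_i')^{n-i}\eta_0(c_i')\psi(c_i+c_i')\Bigr)\,W^\circ\bigl(d_1(c_1')\cdots d_n(c_n')d_n(c_n)\cdots d_1(c_1)\,t\bigr),$$
taken, for a fixed component, over a compact set. The middle factors combine to $d_n(c_nc_n')$. By \eqref{salie}, integration over $c_n,c_n'$ replaces this with $d_n(y_n^2)$, which commutes with all the other factors. We repeat this for $n-1,\dots,1$, and arrive at the relevant component of
$$\int\prod_i|y_i|^{n-1}\psi(2y_i)\cdot W^\circ\bigl(t\,\bs(y_1^2,\dots,y_n^2)\bigr)\,dy.$$
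In view of \eqref{deepH}, it remains to note that
$$\int_F|y|^{n-1}\psi(2y)\,Y^{-\operatorname{val}(y)}dy=\frac{1-q^{-1}}{1-q^{-n}Y^{-1}}-q^{n-1}Y=\frac{1-q^{n-1}Y}{1-q^{-n}Y^{-1}}.\qedhere$$
\end{proof}

\subsection{Symmetric matrices}
\begin{proposition} For $\phi\in\Lambda$, we have $\sU\sU_{\eta_0}(\Phi_0\ast\phi)=\Phi_0\ast\phi R$.\label{Rsym}\end{proposition}
\begin{proof} Let $M$ be the ring of integral $n\times n$ matrices, with additive measure $dg$, and let $\nu$ be the additive volume of $GL(n,\sO)$. Put $\Phi=\nu^{-1}\Phi_0\ast Q^+Q^-$. Formulae \eqref{act} and \eqref{tamagawa} show that
$$\int_M\Phi(\tp g^{-1}sg^{-1})|\det g|^{-n}dg=(\Phi_0\ast Q^-)(s),\qquad\int_M\Phi(\tp gsg)\,dg=(\Phi_0\ast Q^+)(s).$$
Let $\Theta=\sU_{\eta_0}(\Phi_0\ast Q^-)$. We insert the first formula in \eqref{U}, where now $\kappa=1$, and replace $s$ by $\tp gsg$. The powers of $|\det g|$ cancel, and
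$$\Theta(r)=\frac{|\det r|^{-n/2}}{\mu(r)^n}\int\Phi(s)\,\frac{(\det s,\det r)}{|\det s|^{1/2}\mu(\det s)}\int_M\psi\bigl(\tr\tp gsg\,r^{-1}\bigr)\,dg\,ds.$$
Apply \eqref{lattice} to the quadratic form $s\otimes r^{-1}$. The inner integral becomes
$$\mu(s)^n\mu(r)^n(\det s,\det r)\,|\det s|^{-n/2}|\det r|^{n/2}\int_M\psi\bigl(-\tr\tp gs^{-1}g\,r\bigr)\,dg.$$
The measure $|\det s|^{-(n+1)/2}ds$ is invariant under $G$ and under inversion. Substituting $\sigma=\tp gs^{-1}g$, we obtain $\Theta(r)=\hat\Xi(-r)$, where
$$\Xi(\sigma)=|\det\sigma|^{-(n+1)/2}\mu(\det\sigma)^{-1}\mu(\sigma)^n\,(\Phi_0\ast Q^+)(\sigma^{-1}).$$
Since $\Xi\in C_c^\infty(S_n)$, the variable $r$ is bounded on the support of $\Theta$. So is $r^{-1}$, by the definition of $\Theta$. Hence $\Theta\in C_c^\infty(S_n)$, and Fourier inversion gives $\sU\Theta=\Phi_0\ast Q^+$.

The image of any element of $C_c^\infty(S_n)$ under $\sU$ or $\sU_{\eta_0}$ has degrees bounded above. On such functions $Q^-$ acts invertibly, so
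$$\sU_{\eta_0}(\Phi_0\ast\phi)=\Theta\ast(\phi/Q^-).$$
As $\Theta$ has finitely many homogeneous components, applying $\sU$ to the components of the right-hand side gives a finite sum in every degree. This sum is $(\sU\Theta)\ast(\phi/Q^-)=\Phi_0\ast\phi R$.\end{proof}

\subsection{Proof of Theorem \ref{B}}
Let $W_0$ be the Whittaker function of the unit element, so that $W_{\tilde h}=W_0\ast\tilde h$. Let $\Lambda'\subset\Lambda$ be the space of those $\phi$ for which $W_0\ast\phi$ matches $\Phi_0\ast\phi$. It is graded, and it contains $1$ by Proposition \ref{unit}.

The operators $\sV_{\eta_0},\sU_{\eta_0}$ and $\sV,\sU$ preserve matching, degree by degree. Propositions \ref{Rmet} and \ref{Rsym} therefore show that $\Lambda'$ is stable under multiplication by every $R_j$.

It is also stable under $(Y_1\cdots Y_n)^{\pm1}$. Indeed, $Y_1\cdots Y_n$ replaces $J(a)$ by $J(\varpi^{-2}a)$ and $I(a)$ by $q^{-n(n-1)/2}I(\varpi^{-2}a)$, while $\tau(a)=q^{-n(n-1)/2}\tau(\varpi^{-2}a)$.

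Finally,
$$R=(-q^{n-1})^n\,Y_1\cdots Y_n\,\exp\sum_{k\geq1}\frac{q^{-nk}-q^{(1-n)k}}k\,\bigl(Y_1^{-k}+\dots+Y_n^{-k}\bigr).$$
None of the coefficients vanishes, so the $R_j$ and $(Y_1\cdots Y_n)^{\pm1}$ generate $\Lambda$. Hence $\Lambda'=\Lambda$.\hfill$\Box$

\appendix
\section{The metaplectic group and the Weil index}

We collect here the standard facts used above, with our normalisations. The quadratic Hilbert symbol is denoted by $(\,,\,)$.

\subsection{The cover} $\tG$ is the double cover of Kazhdan and Patterson \cite{KP}, with twisting parameter $0$. A function on it is {\em genuine} if it is odd under the kernel $\{\pm1\}$. A unipotent element has a canonical lift: the square of either lift of its unipotent square root. This lift commutes with conjugation and splits the cover over $N$ and $N^-$.

Let $u_i(c)$ and $l_i(c)$ be the lifts of $1+cE_{i,i+1}$ and $1+cE_{i+1,i}$. Put $w_i(c)=u_i(c)l_i(-1/c)u_i(c)$, $w_i=w_i(1)$ and $h_i(c)=w_i(c)w_i^{-1}$. We have the Steinberg relations \cite{St}
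$$w_i(c)=l_i(-1/c)u_i(c)l_i(-1/c),\qquad h_i(c)h_i(c')=(c,c')h_i(cc').$$
The cocycle of \cite{KP} on $T$ is $\prod_{i<j}(a_i,b_j)$. Equivalently, the $i$-th diagonal copy of $F^\times$ lifts to a homomorphism $d_i$, and
\begin{equation}d_i(c)d_j(c')=(c,c')\,d_j(c')d_i(c),\qquad i\neq j.\label{dd}\end{equation}
The maps $h_i(c)$ and $d_{i+1}(1/c)d_i(c)$ differ by a quadratic character. Multiplying the $d_i$ by quadratic characters, we arrange that
\begin{equation}h_i(c)=d_{i+1}(1/c)\,d_i(c),\quad\text{and we put}\enskip\bs(a)=d_n(a_n)\cdots d_1(a_1).\label{hd}\end{equation}
The preimage of a diagonal block is then a cover of the same kind. From $d_i(c)w_id_i(c)^{-1}=h_i(c)w_i$ we get
\begin{equation}w_i\,d_i(c)\,w_i^{-1}=(-1,c)\,d_{i+1}(c).\label{wd}\end{equation}
From $w_i=h_i(1/c)^{-1}w_i(1/c)$ and the Steinberg relations we get
\begin{equation}w_i\,l_i(c)=(-1,c)\,l_i(-1/c)\,h_i(c)\,u_i(1/c).\label{rank1}\end{equation}
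Since $\tG'$ is generated by unipotent and diagonal elements,
\begin{equation}d_1(c)\,m=(c,\det m)\,m\,d_1(c),\qquad m\in\tG'.\label{block}\end{equation}

\subsection{Hecke algebras} In the unramified case the cover splits over $GL(n,\sO)$. Twisting by a character of the determinant, we choose the splitting whose image $K$ contains $d_n(\sO^\times)$. It contains the lifts of all integral unipotent matrices, and hence all $d_i(\sO^\times)$. We give $GL(n,\sO)$ volume $1$, and put $(W\ast\tilde h)(g)=\int_GW(gy)\tilde h(y^{-1})\,dy$ and $\delta(t)=\prod_{i<j}|t_i/t_j|$.

Let $\widetilde\sH$ be the algebra of genuine, compactly supported, $K$-biinvariant functions, supported where $\det$ has even valuation. The last condition is automatic for even $n$; for odd $n$ the remaining spherical functions are central translates of these. The algebra $\widetilde\sH$ has a basis of functions supported on the sets $\pm K\bs(\varpi^{2\lambda})K$, and its constant terms are supported over $\varpi^{2\mathbb Z^n}T(\sO)$. The maps
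$$h\mapsto\sum_{\lambda\in\mathbb Z^n}Y^\lambda\,\delta(\varpi^\lambda)^{-\frac12}\!\int_{N^-}\!h(\varpi^\lambda l)\,dl,\qquad\tilde h\mapsto\sum_{\lambda\in\mathbb Z^n}Y^\lambda\,\delta(\varpi^{2\lambda})^{-\frac12}\!\int_{N^-}\!\tilde h\bigl(\bs(\varpi^{2\lambda})l\bigr)\,dl$$
are isomorphisms of $\sH$ and $\widetilde\sH$ onto $\Lambda$ \cite{Mac,KP,Mc}. They define the correspondence $h\mapsto\tilde h$. By Tamagawa's formula \cite[Ch. V]{Mac}, the function $|\det|^s$ on integral matrices has the Satake transform
\begin{equation}\prod_i\bigl(1-q^{(n-1)/2-s}Y_i\bigr)^{-1}.\label{tamagawa}\end{equation}
Replacing $h(y)$ by $h(y^{-1})$ inverts the $Y_i$.

\subsection{The Weil index} Following \cite{We}, define $\gamma(c)$ by $\int\psi(cz^2)\,dz=\gamma(c)|2c|^{-1/2}$, and put $\mu(c)=\gamma(c)/\gamma(1)$. It depends only on the square class of $c$, and
\begin{equation}\mu(cc')=\mu(c)\mu(c')(c,c'),\qquad\mu(c)^2=(-1,c).\label{mu}\end{equation}
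If $Q\in S_m$ is congruent to $\diag(c_1,\dots,c_m)$, then $\mu(Q)=\prod\mu(c_i)$ depends only on $Q$ and is locally constant. In the sense of distributions,
\begin{equation}\int_{F^m}\psi\bigl(zQ\,\tp z+2z\,\tp y\bigr)\,dz=\gamma(1)^m\mu(Q)\,|\det2Q|^{-1/2}\,\psi\bigl(-yQ^{-1}\,\tp y\bigr).\label{weil}\end{equation}
In the unramified case $\gamma=1$ on units, and integrating \eqref{weil} over $y\in\sO^m$ gives
\begin{equation}\int_{\sO^m}\psi(zQ\,\tp z)\,dz=\mu(Q)\,|\det Q|^{-1/2}\int_{\sO^m}\psi(-yQ^{-1}\,\tp y)\,dy.\label{lattice}\end{equation}
We also have the following form of Sali\'e's identity. If $\varphi\in C_c^\infty(F^\times)$ is invariant under $1+\varpi\sO$, then
\begin{equation}\iint_{|c|,|c'|\leq q}\mu(c')^{-1}|c'|^{-1/2}\,\psi(c+c')\,\varphi(cc')\,dc\,dc'=\int_F\psi(2y)\,\varphi(y^2)\,dy.\label{salie}\end{equation}
Indeed, by the invariance of $\varphi$ the restrictions on $c$ and $c'$ can be dropped. With $\xi=-1/c'$, the left-hand side becomes $\int\mu(\xi)|\xi|^{-1/2}\psi(-1/\xi)\hat\varphi(-\xi)\,d\xi$. By \eqref{weil}, the factor in front of $\hat\varphi$ is $\int\psi(\xi y^2+2y)\,dy$, and Fourier inversion gives the right-hand side.

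\end{document}
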